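\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\infc}{\mathbin{\square}}
\newcommand{\pf}[1]{\medskip\noindent\textbf{Proof of #1:}}

\begin{document}
\title{Randomized Mirror Splitting: Optimal Rates for Composite Finite Sums in Normed Spaces}
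\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the minimization of an average of $n$ convex functions plus a convex term, when the functions are accessed through proximal points. In Euclidean space, smoothing and accelerated variance reduction solve Lipschitz problems with about $\sqrt n/\eps$ calls. In other norms this approach loses a power of $\eps$. We give a randomized method that needs $O(\beta^3C_n\sqrt n/\eps)$ calls in every normed space, where $\beta$ is the unconditionality constant of martingale differences (UMD) and $C_n$ is the cotype~2 constant for $n$ vectors. Both constants also appear in lower bounds. It follows that the rate $1/\eps$ holds in $\ell_2(X)$ if and only if $X$ is a UMD space. In $\ell_p$ the method is explicit and uses $O(n^{1-1/\max\{p,2\}}/\eps)$ calls, which is optimal. For smooth components and $p\ge2$ it uses $O(n\log(1/\eps)+n^{1-1/p}/\sqrt\eps)$ calls, and the second term is optimal. For $p>2$ no gradient method has this dependence on $\eps$. Errors in the proximal points do not accumulate.
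\end{abstract}
\maketitle

\section{Introduction}
Let $(\cE,\norm\cdot)$ be a real normed space of finite dimension, with dual $(\cE^*,\norm\cdot_*)$. The subject of this paper is the problem
\begin{equation}\label{eq:problem}
\min_{x\in\cE}\Big\{F^P(x):=F(x)+P(x)\Big\},\qquad F(x)=\frac1n\sum_{i=1}^nf_i(x).
\end{equation}
\begin{assumption}\label{as:main}
Each $f_i:\cE\to\R$ is convex. The function $P$ is proper, convex, lower semi-continuous and known to the method. Problem \eqref{eq:problem} has a solution $x^*$ with $\norm{x^*}\le R$.
\end{assumption}
We treat $G$-Lipschitz components and $L$-smooth components, with both constants measured in the given norm. The choice of norm matters in applications. Transport costs, which are averaged in barycenter problems, are naturally Lipschitz in $\ell_1$. Lov\'asz extensions, which are averaged in decomposable submodular minimization, are naturally Lipschitz in $\ell_\infty$. Passing to the Euclidean norm costs a power of the dimension.

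Our methods see the components through proximal points. A \emph{kernel} is a proper, convex, lower semi-continuous function $\psi$ of superlinear growth. A \emph{call} consists of an index $i$ and a kernel $\psi$. It returns a pair $(u,g)$, together with $f_i(u)$, such that
\begin{equation}\label{eq:oracle}
u\in\arg\min\{f_i+\psi\},\qquad g\in\partial f_i(u),\qquad -g\in\partial\psi(u).
\end{equation}
Euclidean and Bregman proximal steps are calls. So is a subgradient evaluation, for which $\psi$ is the indicator of a point.

The Euclidean case is well understood. Classical splitting methods converge at the rate $1/T$, see for instance \cite{CP}. Accelerated variance reduction \cite{Katyusha,Song,RECAPP} solves smooth problems with $O(n\log\log n+\sqrt{nLR^2/\eps})$ gradients. Combined with smoothing \cite{Nesterov,AH}, it solves Lipschitz problems with $O(n\log(1/\eps)+\sqrt nGR/\eps)$ proximal calls. Woodworth and Srebro \cite{WS} proved that the leading terms are optimal. They also showed that, for smooth components, proximal points are no more useful than gradients.

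Hien, Nguyen, Xu, Lu and Feng \cite{Hien} developed accelerated randomized mirror descent for \eqref{eq:problem} in a general norm, with inexact proximal points. For non-smooth components they obtain the complexity $O(n/\sqrt\eps+\sqrt n/\eps)$. This requires a strongly convex distance-generating function, and smoothings of the components with error $\mu$ and smoothness $O(1/\mu)$. In $\ell_p$ with $p\ne2$, one of the two requirements always costs a power of the dimension: the first when $p>2$, and the second when $p<2$. A dimension-free bound can still be had by following the smoothing with an optimal gradient method for weakly smooth functions (see \cite{GN}). For fixed $n$ this bound is $\eps^{-2\bar p/(\bar p+2)}$, where $\bar p=\max\{p,p/(p-1)\}$, and it approaches $\eps^{-2}$ at both ends of the scale. The smooth case has a similar obstacle. For $p>2$, gradient methods need $\eps^{-p/(p+2)}$ steps in high dimension \cite{GN,DG}.

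The main exception that we know is Sherman's area convexity \cite{Sherman}, developed further in \cite{CST,JT}. It reaches the rate $\log d/T$ for bilinear games between a box and a simplex, by means of a regularizer that couples the primal and dual variables. This raises three questions about \eqref{eq:problem}. In which norms do the Euclidean rates $1/\eps$ and $1/\sqrt\eps$ survive? What replaces the factor $\sqrt n$? How accurately must the proximal points be computed?

Our main contribution is an answer to these questions. We construct one method, randomized mirror splitting (RMS), and prove the following. Here $\beta$ and $C_n$ are the constants of Definition~\ref{def:const}, and $\theta=1-1/\max\{p,2\}$.
\begin{itemize}
\item In every normed space, RMS has error $O(\beta^3C_n\sqrt n\,GR/T)$ after $T$ calls. In the spaces $\ell_2^N(\cE)$, which have the same $\beta$ and $C_n$, every randomized method has error $\Omega(\max\{\beta,C_n\sqrt n\}GR/T)$ for large $T$ and $N$. Thus the rate $1/T$ characterizes the UMD property (Corollary~\ref{cor:umd}).
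\item In $\ell_p$ with $1<p<\infty$, the optimal error for $T\ge n$ is of order $n^\theta GR/T$. The same holds in $\ell_1^d$ and $\ell_\infty^d$ up to a factor $\log^2d$. In these spaces RMS uses only separable kernels.
\item For smooth components in $\ell_p$ with $p\ge2$, restarted RMS attains the optimal leading term $n^\theta\sqrt{LR^2/\eps}$, again up to logarithms when $p=\infty$. For $p>2$, proximal points are therefore polynomially stronger than gradients.
\item It is enough to solve each proximal problem to duality gap $O(\eps)$.
\end{itemize}
To our knowledge these bounds are new outside Euclidean space, as is the link between splitting methods and the UMD property.

Several ingredients come from earlier work. Coupled regularizers are Sherman's idea, and Definition~\ref{def:reg} strengthens his condition. The use of points on the graphs of the $\partial f_i$ to obtain linear inequalities comes from projective splitting \cite{ES}. We construct regularizers by Burkholder's method \cite{B81}, and in $\ell_p$ from a function of Nazarov and Treil \cite{NT}. Martingale type is known to govern online mirror descent \cite{SST}. The UMD property is known to govern adaptive online learning \cite{FRS}, from which we borrow the use of auxiliary random signs. Our hard instances use pairs of interlaced chains as in \cite{WS}, and staggered maxima as in \cite{NY}.

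\textbf{Paper structure.} Sect.~\ref{sec:pre} introduces the regularizers. Sect.~\ref{sec:alg} describes and analyzes the method. Lower bounds are in Sect.~\ref{sec:lower}, and all proofs are collected in the Appendix.

\section{Preliminaries}\label{sec:pre}
We write $s'$ for the exponent conjugate to $s$, $f^*$ for the convex conjugate of $f$, and $\norm{\xi}_{L_s}=(\E\norm\xi^s)^{1/s}$. The space $\ell_s^N(\cE)$ is $\cE^N$ with the norm $(\frac1N\sum_{\omega}\norm{x(\omega)}^s)^{1/s}$. Its dual is $\ell_{s'}^N(\cE^*)$ under the pairing $\frac1N\sum_\omega\ip{y(\omega)}{x(\omega)}$. The letter $\sigma$ always denotes independent uniform signs.

\begin{definition}\label{def:const}
For $1<s<\infty$, the \emph{UMD constant} $\beta_s$ of $\cE$ is the least number such that
\begin{equation}\label{eq:umd}
\Big\|\sum_t\kappa_td_t\Big\|_{L_s}\le\beta_s\Big\|\sum_td_t\Big\|_{L_s}
\end{equation}
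for all $\cE$-valued martingale differences $d_t$ on a finite probability space and all predictable $\kappa_t\in[-1,1]$. We put $\beta=\beta_2$. The \emph{cotype constant} $C_n$ is the least number such that $\sum_{i=1}^n\norm{e_i}^2\le C_n^2\,\E\norm{\sum_{i=1}^n\sigma_ie_i}^2$ for all $e_1,\dots,e_n\in\cE$.
\end{definition}
A Banach space is a UMD space if $\beta$ is bounded over its finite-dimensional subspaces. We use the following standard facts \cite[Chapters 4 and 7]{HNVW}.
\begin{itemize}
\item The spaces $\cE$, $\cE^*$ and $\ell_2^N(\cE)$ have the same $\beta$. The spaces $\cE$ and $\ell_2^N(\cE)$ have the same $C_n$.
\item We have $1\le C_n\le\sqrt n$ and $C_n\le C_{kn}\le\sqrt k\,C_n$.
\item In $\ell_p^d$ we have $\beta_p=\bar p-1$, by Burkholder's inequality \cite{B84}.
\end{itemize}
Inequality \eqref{eq:umd} remains true if the martingale has a constant initial term, as one sees by multiplying the martingale by an independent sign.

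We work with points $z=(x,y)$, where $x\in\cE$ and $y=(y_1,\dots,y_m)\in(\cE^*)^m$. Increments are written $\Delta=(a,b)$ and $\Delta'=(a',b')$.

\begin{definition}\label{def:reg}
A convex function $r$ on $\cE\times(\cE^*)^m$ of superlinear growth is a \emph{splitting regularizer} of order $m$, exponent $s\in(1,\infty)$ and size $\Theta$ if
\begin{equation}\label{eq:size}
0\le r(x,y)\le\Theta\Big(\norm x^s+\frac1m\sum_{k=1}^m\norm{y_k}_*^{s'}\Big)
\end{equation}
and, for all $z,\Delta,\Delta'$ and all $k\le m$,
\begin{equation}\label{eq:four}
\E\,r(z+\sigma\Delta+\sigma'\Delta')\ge r(z)+|\ip{b'_k}{a}|.
\end{equation}
\end{definition}
In Euclidean space one may take $r=\frac12(\sqrt m\norm x^2+m^{-1/2}\sum_k\norm{y_k}^2)$. Area convexity controls the antisymmetric form $\ip{b'}a-\ip b{a'}$, whereas \eqref{eq:four} controls each of its two terms. The gain is that $r$ can be split into a primal kernel and its conjugate.

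\begin{lemma}\label{lem:kernel}
Let $\rho$ be a finite convex function of superlinear growth that satisfies \eqref{eq:four}, and let $z$ minimize $\Psi=32\rho+\ell$, where $\ell$ is linear. Put $H(\Delta)=\Psi(z+\Delta)-\Psi(z)$ and $\phi(a)=\frac14\min_bH(a,b)$. Then $\phi$ is a finite kernel. For every $(a,b)$ and every $c\in\operatorname{conv}\{\pm2b_1,\dots,\pm2b_m\}$,
\[
\phi(a)\le\tfrac14H(a,b)\qquad\text{and}\qquad\phi^*(c)\le\tfrac14H(a,b).
\]
\end{lemma}

\begin{proposition}\label{prop:general}
Every $\cE$ has a splitting regularizer of order $m$, exponent $2$ and size $2\beta^2C_m\sqrt m$.
\end{proposition}

In $\ell_p$ there is a formula. Let $q=\bar p/(\bar p-1)\le2$ and $\gamma=(q-1)/6$. For vectors $\xi,\eta$ in two Euclidean spaces, the Nazarov--Treil function \cite{NT,DV} is
\[
Q(\xi,\eta)=|\xi|^{\bar p}+|\eta|^q+\gamma\cdot
\begin{cases}|\xi|^2|\eta|^{2-q},&|\xi|^{\bar p}\le|\eta|^q,\\[2pt]
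\frac2{\bar p}|\xi|^{\bar p}+(\frac2q-1)|\eta|^q,&|\xi|^{\bar p}\ge|\eta|^q.\end{cases}
\]
\begin{proposition}\label{prop:lp}
Let $\cE=\ell_p^d$ with $1<p<\infty$, and let $\mu=m^\theta$. Let $x^{(j)}\in\R$ and $y^{(j)}\in\R^m$ collect the $j$-th coordinates of $x$ and of $y_1,\dots,y_m$. Put
\[
r(x,y)=\frac{2\mu}{\gamma}\sum_{j=1}^dQ\big(x^{(j)},y^{(j)}/\mu\big)\qquad\text{if }p\ge2,
\]
and exchange the two arguments of $Q$ if $p<2$. Then $r$ is a splitting regularizer of order $m$, exponent $p$ and size $14\bar p\,m^\theta$.
\end{proposition}

\section{Randomized Mirror Splitting}\label{sec:alg}
\subsection{Algorithm Description}
Algorithm~\ref{alg:rms} uses a regularizer of order $2n$. We write $f_0=P$, and for every $y\in(\cE^*)^{2n}$ we use the abbreviation
\[
y_0=-\frac1n\sum_{i=1}^ny_i .
\]
For $i\le n$, the variable $y_i$ estimates a subgradient of $f_i$ at the solution. Each call yields a linear loss, and the iterate minimizes the regularizer plus the sum of past losses. The kernel is obtained by minimizing this same function over the dual variables. By Lemma~\ref{lem:kernel}, the proximal step then pays for the movement of the iterate. The extra variables $y_{n+1},\dots,y_{2n}$ receive the dual losses with random signs. Their role is to keep the sampling error small.

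\begin{algorithm}[ht]
\caption{Randomized Mirror Splitting (RMS)}\label{alg:rms}
\begin{algorithmic}[1]
\State Fix a splitting regularizer $r$ of order $2n$ and a scale $\lambda>0$.
\State Set $\Psi_0(x,y)=32\lambda R\;r(x/R,\,y/\lambda)$.
\For{$t=1,\dots,T$}
\State Find $z_t=(x_t,y_t)\in\arg\min\Psi_{t-1}$.
\State Let $\phi_t(a)=\frac14\big(\min_y\Psi_{t-1}(x_t+a,y)-\Psi_{t-1}(z_t)\big)$.
\State Draw $i_t$ uniformly from $\{1,\dots,n\}$, and an independent sign $\sigma_t$.
\For{$i\in\{0,i_t\}$}
\State Call $f_i$ with the kernel $u\mapsto\phi_t(u-x_t)-\ip{y_{t,i}}u$ and receive $(u_{t,i},g_{t,i})$.
\State Set $w_{t,i}=u_{t,i}-x_t$ and $v_{t,i}=g_{t,i}-y_{t,i}$.
\EndFor
\State Set $\Psi_t=\Psi_{t-1}+\ell_t$, where
\[
\ell_t(x,y)=\ip{v_{t,0}+v_{t,i_t}}x+\ip{y_0}{w_{t,0}}+\ip{y_{i_t}+\sigma_ty_{n+i_t}}{w_{t,i_t}}.
\]
\EndFor
\State Return $\hat x=\frac1T\sum_{t=1}^Tu_{t,0}$.
\end{algorithmic}
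\end{algorithm}

The calls may be inexact. We only require that each answer has duality gap at most $\delta\ge0$:
\begin{equation}\label{eq:inexact}
f_i(u)+\psi(u)+f_i^*(g)+\psi^*(-g)\le\delta .
\end{equation}
For $\delta=0$ this is \eqref{eq:oracle}. We assume that the answer is a function of the call. With the regularizer of Proposition~\ref{prop:lp}, the kernel $\phi_t$ is separable. Step~4 then splits over the coordinates, and each piece reduces to a convex problem in two real variables because $Q$ is radial.

\subsection{Convergence analysis}
We define $u_{t,i},g_{t,i},w_{t,i},v_{t,i}$ for \emph{every} $i\in\{0,\dots,n\}$, using the answer that the call to $f_i$ would have returned. These vectors are determined by the draws before time $t$. Put
\[
K_{t,i}=\phi_t(w_{t,i})+\phi_t^*(-v_{t,i}).
\]
The first lemma is a regret bound that holds on every run. The second bounds the sampling error by the signed sums that the method tracks.

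\begin{lemma}\label{lem:regret}
For every point $\hat z$, we have $\sum_{t=1}^T\big(\ell_t(z_t)-\ell_t(\hat z)-K_{t,0}-K_{t,i_t}\big)\le\Psi_0(\hat z)$.
\end{lemma}

\begin{lemma}\label{lem:noise}
For $1\le i\le n$, let
\[
M_i=\sum_{t=1}^T\Big(\mathbf 1_{\{i_t=i\}}-\frac1n\Big)w_{t,i},\qquad S_i=\sum_{t=1}^T\sigma_t\mathbf 1_{\{i_t=i\}}w_{t,i}.
\]
Then $\norm{M_i}_{L_s}\le\beta_s\norm{S_i}_{L_s}$.
\end{lemma}

\begin{proposition}\label{prop:main}
Let $r$ have exponent $s$ and size $\Theta$. Choose any $\hat y_i\in\partial f_i(\hat x)$ for $1\le i\le n$, and put $Y=(\E\frac1n\sum_{i}\norm{\hat y_i}_*^{s'})^{1/s'}$. Then
\[
\E F^P(\hat x)-F^P(x^*)\le\frac{32\Theta\lambda R}{T}\Big(1+\Big(\frac{\beta_sY}{\lambda}\Big)^{s'}\Big)+2\delta .
\]
\end{proposition}

\begin{theorem}[Lipschitz components]\label{thm:lip}
Suppose that each $f_i$ is $G$-Lipschitz. With $\lambda=\beta_sG$,
\[
\E F^P(\hat x)-F^P(x^*)\le\frac{64\beta_s\Theta\,GR}{T}+2\delta .
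\]
The regularizer can be chosen so that the first term is at most
\begin{itemize}
\item[(i)] $256\,\beta^3C_n\sqrt n\;GR/T$ in any normed space;
\item[(ii)] $O(\bar p^{\,2}n^\theta GR/T)$ in $\ell_p^d$ for $1<p<\infty$;
\item[(iii)] $O(\log^2(2d)\sqrt n\,GR/T)$ in $\ell_1^d$, and $O(\log^2(2d)\,nGR/T)$ in $\ell_\infty^d$.
\end{itemize}
\end{theorem}

\begin{remark}
Part (iii) gives the complexity $\sqrt n/\eps$ of \cite{Hien,WS}, up to logarithms, for arbitrary Lipschitz functions in $\ell_1$, with no smoothing. Part (i) also covers the Schatten $p$-norms for $1<p<\infty$, which are UMD and have cotype $\max\{p,2\}$ \cite{HNVW}. It gives the error $O_p(n^\theta GR/T)$ there. For $T<n$, stochastic mirror descent has the better rate $T^{-1/\max\{p,2\}}$ in $\ell_p$, and the two bounds meet at $T=n$.
\end{remark}

\subsection{Extension to Smooth Problems}
Suppose now that $\norm{\nabla f_i(x)-\nabla f_i(x')}_*\le L\norm{x-x'}$ for all $x,x'$ and $i$. Proposition~\ref{prop:main} depends only on the size of the gradients at the output. This size can be reduced by subtracting the gradients at a good reference point, as is usual in variance reduction.

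Let $a_0$ minimize $\ip{\nabla F(0)}x+P(x)+\frac L2\norm x^2$. For $k=1,2,\dots$, compute all the gradients $\nabla f_i(a_{k-1})$, and let $a_k$ be the output of Algorithm~\ref{alg:rms} for the functions
\[
f_i-\ip{\nabla f_i(a_{k-1})}{\cdot}\qquad\text{and}\qquad P+\ip{\nabla F(a_{k-1})}{\cdot},
\]
with $T_k=\lceil512\beta_s\Theta\,2^{k/2}\rceil$ iterations and scale $\lambda_k=512\beta_s^2\Theta LR/T_k$.

\begin{theorem}[Smooth components]\label{thm:smooth}
If $r$ has exponent $s\ge2$ and size $\Theta$, then
\[
\E F^P(a_k)-F^P(x^*)\le2^{-k}LR^2+4\delta .
\]
For $\eps\le LR^2$, expected error $\eps+4\delta$ is therefore reached with
\[
O\Big(n\log\frac{2LR^2}{\eps}+A\sqrt{\frac{LR^2}{\eps}}\Big)
\]
calls. Here $A=\beta^3C_n\sqrt n$ in any normed space, $A=p^2n^{1-1/p}$ in $\ell_p^d$ for $2\le p<\infty$, and $A=n\log^2(2d)$ in $\ell_\infty^d$.
\end{theorem}

\begin{remark}
In $\ell_\infty^d$ this is the accelerated rate $T^{-2}$, up to logarithms, while gradient methods are limited to $T^{-1}$ \cite{GN,DG}. The accuracy $\delta=O(\eps)$ suffices in every call. In comparison, the gradient method of \cite{Hien}, which has a weaker oracle, asks for proximal errors that decay faster than the inverse cube of the stage number.
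\end{remark}

\section{Lower Bounds}\label{sec:lower}
We consider all randomized methods that make $T$ adaptive exact calls to $f_1,\dots,f_n$, with arbitrary kernels, and then return a point. Let $\Err_T(\cE,n)$ be the least expected error that such a method can guarantee for $1$-Lipschitz components and $R=1$. The guarantee must hold however the oracle chooses among exact answers. For general $G$ and $R$ the least error is $GR\,\Err_T$. Throughout this section $n\ge2$, and $c_0>0$ denotes an absolute constant.

All our instances come from one construction, which turns martingales into convex functions.

\begin{definition}\label{def:pattern}
Let $2\le s\le\infty$, let $m\ge1$, and let $K\geq 2$ be even. A \emph{pattern with gap $c>0$} consists of filtrations $(\cG_{i,k})_{k=1}^K$ for $1\le i\le m$ on a finite probability space, and random vectors $\zeta\in\cE$ and $y_{i,k}\in\cE^*$, such that:
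\begin{itemize}
\item[(a)] $y_{i,k}$ is $\cG_{i,k}$-measurable, and $\E[y_{i,l}\mid\cG_{1,k_1},\dots,\cG_{m,k_m}]=y_{i,k_i}$ for all $k_1,\dots,k_m$ and all $l\ge k_i$;
\item[(b)] $\norm\zeta_{L_s}\le1$ and $\norm{y_{i,k}}_{L_{s'}}\le1$;
\item[(c)] for some real $\alpha$, the mean $\E\ip{y_{i,k}}\zeta$ equals $\alpha$ for odd $k$ and $\alpha+c$ for even $k$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:pattern}
Suppose that there is a pattern with $m=\lfloor n/2\rfloor$ and gap $c$, and let $T\le m(K-1)/2$. If $N$ is large enough, every method with $T$ calls in $\ell_s^N(\cE)$ has expected error at least $c/24$ on some instance with $P=0$, $G=3$ and $R=2$. The components of this instance are nonnegative and vanish at $x^*$. The statement remains true if kernels are only required to be coercive.
\end{proposition}

\begin{theorem}[General norms]\label{thm:lower}
For every $\cE$ and all sufficiently large $T$,
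\[
c_0\max\{\beta,\;C_n\sqrt n\}\;\le\;T\,\sup_N\Err_T\big(\ell_2^N(\cE),n\big)\;\le\;256\,\beta^3C_n\sqrt n .
\]
The upper bound holds for every $T\ge1$, and the lower bound $c_0C_n\sqrt n$ holds for every $T\ge n$.
\end{theorem}
Some enlargement of $\cE$ is needed here, since cutting-plane methods converge linearly in any fixed dimension. Because $C_n\le\sqrt n$, the theorem immediately gives the following characterization.

\begin{corollary}\label{cor:umd}
Let $X$ be a Banach space and fix $n\ge2$. The quantity $T\,\Err_T(\ell_2^N(\cE),n)$ is bounded over all $T$, all $N$ and all finite-dimensional subspaces $\cE\subset X$ if and only if $X$ is a UMD space.
\end{corollary}

There are uniformly convex spaces that are not UMD \cite{Bourgain}. So uniform convexity, which is enough for dimension-free rates of mirror descent, is not enough for the rate $1/T$ of splitting.

\begin{theorem}[$\ell_p$ norms]\label{thm:lowerlp}
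Let $1\le p\le\infty$ and $T\ge n$. There is a dimension $d$, bounded by a polynomial in $T$, for which the following hold.
\begin{itemize}
\item[(i)] $\Err_T(\ell_p^d,n)\ge c_0\,n^\theta/T$.
\item[(ii)] If $p\ge2$, every method with $T$ calls has, on some instance with $L$-smooth components, expected error at least
\[
\frac{c_0}{\min\{p,\log(2d)\}}\cdot\frac{n^{2\theta}LR^2}{T^2}.
\]
\end{itemize}
\end{theorem}
Thus the bounds for $\ell_p$ in Theorem~\ref{thm:lip}, and the leading terms for $\ell_p$ in Theorem~\ref{thm:smooth}, are optimal. The remaining factor depends only on $p$ when $1<p<\infty$, and it is polylogarithmic in $d$ when $p\in\{1,\infty\}$.

\section{Conclusion}
We have shown that the Euclidean rates for composite finite sums extend to every UMD norm when the proximal kernels may be chosen adaptively. For Lipschitz problems the UMD property is also necessary, and the cotype determines the dependence on $n$. These results concern oracle complexity. The regularizer for a general norm is not explicit, and the cost of a call depends on the components. Our bounds leave open the exact power of $\beta$, which is between one and three for fixed $n$. They also leave open the additive term in the smooth case, and the complexity of smooth problems in $\ell_p$ for $p<2$.

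\appendix
\section*{Appendix: Technical Proofs}

\pf{Lemma \ref{lem:kernel}}
The function $H$ is convex and nonnegative, $H(0)=0$, and $H/32$ satisfies \eqref{eq:four}. Apply \eqref{eq:four} at the point $(\Delta+\Delta')/4$ with the increments $\Delta/4$ and $\Delta'/4$. The four resulting points are $0$, $\Delta/2$, $\Delta'/2$ and $(\Delta+\Delta')/2$. By convexity, the mean of $H$ over them is at most $\frac14(H(\Delta)+H(\Delta'))$. Hence
\[
2|\ip{b'_k}a|\le\tfrac14H(a,b)+\tfrac14H(a',b').
\]
Minimizing over $b$ and then taking the supremum over $a$ gives $\phi^*(\pm2b'_k)\le\frac14H(a',b')$. This bound extends to the convex hull because $\phi^*$ is convex. The bound on $\phi$ holds by definition. Finally, $\phi$ is finite and convex, and it is superlinear because $\phi^*$ is finite everywhere. \qed

\pf{Proposition \ref{prop:general}}
A \emph{walk} from $z$ is a finite sequence with $z_0=z$ and $z_t=z_{t-1}+\sigma_t\Delta_t+\sigma'_t\Delta'_t$ for $t\le\tau$, together with indices $k_t\le m$. The quantities $\Delta_t$, $\Delta'_t$ and $k_t$ may depend only on earlier signs. The \emph{gain} of the walk is $\Gamma=\sum_t|\ip{b'_{t,k_t}}{a_t}|$. Put $U(x,y)=\norm x^2+\frac1m\sum_k\norm{y_k}_*^2$ and $\Lambda=\frac12\beta^2C_m\sqrt m$. We claim that
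\begin{equation}\label{eq:walk}
\E\Gamma\le\Lambda\,\E U(z_\tau).
\end{equation}
Let $\kappa_t$ be the sign of $\ip{b'_{t,k_t}}{a_t}$, and let $\tilde\sigma_t$ be signs independent of the walk. Put
\[
A_k=\sum_{t:\,k_t=k}\tilde\sigma_t\kappa_ta_t,\qquad B_k=\sum_t\tilde\sigma_tb'_{t,k}.
\]
Then $\E\Gamma=\sum_k\E\ip{B_k}{A_k}$. Given the walk, the vectors $A_k$ are independent and symmetric. Therefore
\[
\sum_k\E\norm{A_k}^2\le C_m^2\,\E\Big\|\sum_t\tilde\sigma_ta_t\Big\|^2=C_m^2\,\E\Big\|\sum_t\tilde\sigma_t\sigma_ta_t\Big\|^2\le C_m^2\beta^2\,\E\norm{x_\tau}^2 .
\]
The last step is \eqref{eq:umd} for fixed $\tilde\sigma$. It is applied to the martingale with differences $\sigma_1a_1,\sigma'_1a'_1,\sigma_2a_2,\dots$ and the multipliers $\tilde\sigma_1,0,\tilde\sigma_2,0,\dots$. The same argument in $\cE^*$ gives $\E\norm{B_k}_*^2\le\beta^2\E\norm{y_{\tau,k}}_*^2$. The Cauchy--Schwarz inequality now yields \eqref{eq:walk}.

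Define $r_0(z)=\inf\E[\Lambda U(z_\tau)-\Gamma]$, where the infimum is over all walks from $z$. By \eqref{eq:walk} and the empty walk, $0\le r_0\le\Lambda U$. Taking one prescribed step and then continuing with nearly optimal walks shows that $r_0$ satisfies \eqref{eq:four}. With $\Delta'=0$ this says that $r_0$ is midpoint convex. Since $r_0$ is locally bounded, it is convex. Thus $r=r_0+U$ is a splitting regularizer of size $\Lambda+1\le2\beta^2C_m\sqrt m$. \qed

\pf{Proposition \ref{prop:lp}}
The function $Q$ is continuously differentiable, because its two branches are tangent in the equality case of Young's inequality. It satisfies $|\xi|^{\bar p}+|\eta|^q\le Q\le\frac76(|\xi|^{\bar p}+|\eta|^q)$. Let $\omega=\max\{|\xi|^{\bar p-2},|\eta|^{2-q}\}$. We first check the known bound \cite{NT,DV}
\begin{equation}\label{eq:hess}
\nabla^2Q\big[(h,k),(h,k)\big]\ge\gamma\big(\omega|h|^2+|k|^2/\omega\big)
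\end{equation}
at points with $\eta\ne0$ and $|\xi|^{\bar p}\ne|\eta|^q$. The second derivative of $|\eta|^q$ is at least $(q-1)|\eta|^{q-2}|k|^2\ge6\gamma|k|^2/\omega$. If $|\xi|^{\bar p}>|\eta|^q$, then $\omega=|\xi|^{\bar p-2}$, and the second derivative of $|\xi|^{\bar p}$ is at least $\omega|h|^2$. Otherwise $\omega=|\eta|^{2-q}$ and $|\xi|\le|\eta|^{q-1}$. The second derivative of $|\xi|^2|\eta|^{2-q}$ is then at least
\[
2\omega|h|^2-4|h||k|-|k|^2/\omega\ \ge\ \omega|h|^2-5|k|^2/\omega .
\]
In both cases \eqref{eq:hess} follows.

Since $Q$ is $C^1$ and piecewise $C^2$, it is convex. By \eqref{eq:hess}, its second derivatives in two fixed directions $(h,k)$ and $(h',k')$ add up to at least $2\gamma J$ almost everywhere, where $J=\max\{|h||k'|,|h'||k|\}$. A mollification $\tilde Q$ of $Q$ satisfies the same inequality everywhere. So the convex function
\[
\chi(s_1,s_2)=\tilde Q\big((\xi,\eta)+s_1(h,k)+s_2(h',k')\big)
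\]
has Laplacian at least $2\gamma J$. Its mean on the unit circle is therefore at least $\chi(0,0)+\gamma J/2$. On the square $[-1,1]^2$, convexity bounds $\chi$ by the bilinear interpolant of its four corner values. The mean of this interpolant on the circle is $\E\chi(\sigma,\sigma')$. Hence $\E\chi(\sigma,\sigma')\ge\chi(0,0)+\gamma J/2$, and this passes to $Q$ in the limit. Summing over the coordinates,
\[
\E r(z+\sigma\Delta+\sigma'\Delta')-r(z)\ge\sum_j|a^{(j)}|\,|b'^{(j)}|\ge|\ip{b'_k}a| .
\]

For the size, compare the Euclidean and $\ell_{p'}$ norms on $\R^m$. This gives $|y^{(j)}/\mu|^{p'}\le\frac1m\sum_k|y_k^{(j)}|^{p'}$ for $p'\le2$ and also for $p'\ge2$. So \eqref{eq:size} holds with $\Theta=\frac{2\mu}\gamma\cdot\frac76=14(\bar p-1)\mu$. \qed

\pf{Lemma \ref{lem:regret}}
The function $\Psi_0/32$ satisfies \eqref{eq:four}, so Lemma~\ref{lem:kernel} applies to each $\Psi_{t-1}$. Let $H_t(\Delta)=\Psi_{t-1}(z_t+\Delta)-\Psi_{t-1}(z_t)$. Four applications of the Fenchel--Young inequality give
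\[
-\ell_t(a,b)\le K_{t,0}+K_{t,i_t}+2\phi_t(a)+\phi_t^*(-b_0)+\phi_t^*(-b_{i_t}-\sigma_tb_{n+i_t}).
\]
Both arguments of $\phi_t^*$ lie in $\operatorname{conv}\{\pm2b_k\}$. By Lemma~\ref{lem:kernel}, $-\ell_t(\Delta)\le K_{t,0}+K_{t,i_t}+H_t(\Delta)$. Consequently
\[
\min\Psi_t\ge\min\Psi_{t-1}+\ell_t(z_t)-K_{t,0}-K_{t,i_t}.
\]
Sum over $t$, and use $\min\Psi_0\ge0$ and $\min\Psi_T\le\Psi_0(\hat z)+\sum_t\ell_t(\hat z)$. \qed

\pf{Lemma \ref{lem:noise}}
At time $t$, reveal first $\sigma_t$ and then $i_t$. In this filtration, $S_i$ is the sum of the martingale differences
\[
\tfrac1n\sigma_tw_{t,i}\qquad\text{and}\qquad\sigma_t\big(\mathbf 1_{\{i_t=i\}}-\tfrac1n\big)w_{t,i},\qquad t=1,\dots,T.
\]
Multiplying them by the predictable factors $0$ and $\sigma_t$, respectively, turns $S_i$ into $M_i$. Now apply \eqref{eq:umd}. \qed

\pf{Proposition \ref{prop:main}}
The run takes place on a finite probability space. Put $\hat y_0=-\frac1n\sum_{i=1}^n\hat y_i$, and for $0\le i\le n$ let
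\[
e_{t,i}=\ip{v_{t,i}}{x_t-x^*}+\ip{y_{t,i}}{w_{t,i}}-K_{t,i}.
\]
This quantity is determined before time $t$. We drop the subscripts of $u,g,v,w,K$ for a moment. For the kernel of Step~8, condition \eqref{eq:inexact} reads
\[
\big[f_i(u)+f_i^*(g)-\ip gu\big]+\big[K+\ip vw\big]\le\delta .
\]
Since $f_i^*(g)\ge\ip g{x^*}-f_i(x^*)$, we get $f_i(u)-f_i(x^*)\le\ip g{u-x^*}+\delta-K-\ip vw$. Write $g-\hat y_i=v+(y_{t,i}-\hat y_i)$ and $u-x^*=w+(x_t-x^*)$. The term $\ip vw$ cancels, and we obtain
\begin{equation}\label{eq:one}
f_i(u_{t,i})-f_i(x^*)-\ip{\hat y_i}{u_{t,i}-x^*}\le\delta+e_{t,i}-\ip{\hat y_i}{w_{t,i}}+\ip{y_{t,i}-\hat y_i}{x_t-x^*}.
\end{equation}
Add \eqref{eq:one} for $i=0$ to its average over $1\le i\le n$. The last terms cancel, by the definition of $y_{t,0}$ and $\hat y_0$. The left side becomes
\[
P(u_{t,0})+\frac1n\sum_{i=1}^n\big(f_i(u_{t,i})-\ip{\hat y_i}{u_{t,i}-u_{t,0}}\big)-F^P(x^*).
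\]
We have $f_i(u_{t,i})\ge f_i(\hat x)+\ip{\hat y_i}{u_{t,i}-\hat x}$, and $\hat x$ is the mean of the points $u_{t,0}$. So the sum of the left sides over $t$ is at least $T(F^P(\hat x)-F^P(x^*))$. Therefore
\begin{equation}\label{eq:virtual}
T\big(F^P(\hat x)-F^P(x^*)\big)\le2\delta T+\sum_t\Big[e_{t,0}-\ip{\hat y_0}{w_{t,0}}+\frac1n\sum_{i=1}^n\big(e_{t,i}-\ip{\hat y_i}{w_{t,i}}\big)\Big].
\end{equation}

Let $\hat y_{n+1},\dots,\hat y_{2n}$ be any random vectors. Lemma~\ref{lem:regret} at $\hat z=(x^*,\hat y_1,\dots,\hat y_{2n})$ says that
\begin{multline*}
\sum_t\Big[e_{t,0}-\ip{\hat y_0}{w_{t,0}}+e_{t,i_t}-\ip{\hat y_{i_t}}{w_{t,i_t}}+\sigma_t\ip{y_{t,n+i_t}}{w_{t,i_t}}\Big]\\
\le\Psi_0(\hat z)+\sum_{i=1}^n\ip{\hat y_{n+i}}{S_i}.
\end{multline*}
The terms containing $\sigma_t$ on the left have mean zero, and $\E e_{t,i_t}=\E\frac1n\sum_ie_{t,i}$. Comparing with \eqref{eq:virtual} gives
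\begin{equation}\label{eq:almost}
T\big(\E F^P(\hat x)-F^P(x^*)\big)\le2\delta T+\E\Psi_0(\hat z)+\E\sum_{i=1}^n\big(\ip{\hat y_i}{M_i}+\ip{\hat y_{n+i}}{S_i}\big).
\end{equation}
Put $Z=(\E\frac1n\sum_i\norm{S_i}^s)^{1/s}$. By H\"older's inequality and Lemma~\ref{lem:noise}, $\E\sum_i\ip{\hat y_i}{M_i}\le n\beta_sYZ$. By duality, we can choose the vectors $\hat y_{n+i}$ so that
\[
\E\frac1n\sum_i\norm{\hat y_{n+i}}_*^{s'}\le(\beta_sY)^{s'}\qquad\text{and}\qquad\E\sum_i\ip{\hat y_{n+i}}{S_i}=-n\beta_sYZ .
\]
The last term of \eqref{eq:almost} is then nonpositive. Since $\beta_s\ge1$, \eqref{eq:size} gives $\E\Psi_0(\hat z)\le32\Theta\lambda R\,(1+(\beta_sY/\lambda)^{s'})$. \qed

\pf{Theorem \ref{thrm:lip@}}
The first claim is Proposition~\ref{prop:main} with $Y\le G$. Part (i) follows from Proposition~\ref{prop:general} and $C_{2n}\le\sqrt2C_n$. Part (ii) follows from Proposition~\ref{prop:lp} and $\beta_p\le\bar p$. For (iii), let $p_0=\max\{2,\log d\}$. Apply (ii) in $\ell_{p_0}^d$ in place of $\ell_\infty^d$, and in $\ell_{p_0'}^d$ in place of $\ell_1^d$. In each case the two norms agree within a factor $e$. \qed

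\pf{Theorem \ref{thm:smooth}}
Let $E_k=\E F^P(a_k)-F^P(x^*)$. Smoothness and convexity give $E_0\le LR^2/2$. The standard inequality for smooth convex functions (see \cite[Lemma 2.4]{Hien}) and the optimality of $x^*$ give, for all $x$,
\[
\frac1n\sum_i\norm{\nabla f_i(x)-\nabla f_i(x^*)}_*^2\le2L\big(F^P(x)-F^P(x^*)\big).
\]
Stage $k$ has the same objective $F^P$, and its gradients at the output are $\nabla f_i(a_k)-\nabla f_i(a_{k-1})$. Apply Proposition~\ref{prop:main} conditionally on $a_{k-1}$. Since $s'\le2$, we may bound $Y^2$ by the second moment of these gradients, and we may use $\xi^{s'}\le1+\xi^2$ for $\xi\ge0$. Taking expectations,
\begin{align*}
E_k&\le\frac{32\Theta R}{T_k}\Big(2\lambda_k+\frac{4\beta_s^2L\,(E_k+E_{k-1})}{\lambda_k}\Big)+2\delta\\
&=\frac{2^{15}\beta_s^2\Theta^2LR^2}{T_k^2}+\frac{E_k+E_{k-1}}4+2\delta .
\end{align*}
Hence $E_k\le\frac13E_{k-1}+\frac14\,2^{-k}LR^2+\frac83\delta$, and the stated bound follows by induction. Stage $k$ makes $n+T_k$ calls to the components. The values of $A$ are obtained as in Theorem~\ref{thm:lip}. \qed

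\pf{Proposition \ref{prop:pattern}}
\emph{The instance.} Take $N$ independent copies of the pattern. They form random vectors $X\in\ell_s^N(\cE)$ (the copies of $\zeta$) and $Y_{i,k}\in\ell_{s'}^N(\cE^*)$. Put $\eta=c/(24K)$ and $\pi_k(x)=(K-k)\eta(1+\norm x)$. For $1\le i\le m$ define
\begin{align*}
f_{2i-1}(x)&=\max\Big\{0,\ \max_{k\text{ odd}}\big[\ip{Y_{i,k}}x-\alpha-\tfrac c4+\pi_k(x)\big]\Big\},\\
f_{2i}(x)&=\max\Big\{0,\ \max_{k\text{ even}}\big[\alpha+\tfrac{3c}4-\ip{Y_{i,k}}x+\pi_k(x)\big]\Big\}.
\end{align*}
If $n$ is odd, let $f_n=0$. Let $\mathcal A$ be the event that $\norm X\le2$, that all $\norm{Y_{i,k}}_*\le2$, and that every $\ip{Y_{i,k}}X$ is within $c/8$ of its mean. For large $N$, the law of large numbers gives $\Pr(\mathcal A)\ge3/4$. Since $c\le2$, all components are $3$-Lipschitz on $\mathcal A$. They also vanish at $X$ on $\mathcal A$, because $\pi_k(X)\le c/8$. So $X$ is a solution and the optimal value is $0$.

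Fix a Euclidean norm on the space and on its dual. The oracle returns the minimizer $u$ of least Euclidean norm, and then the admissible $g$ of least Euclidean norm. It is enough to bound the average error of a deterministic method on $\mathcal A$.

\emph{An ideal run.} We call the pair $f_{2i-1},f_{2i}$ the $i$-th chain. Each chain has a level $k_i$, initially $1$. The information available is $\cG_{1,k_1},\dots,\cG_{m,k_m}$, for all $N$ copies. When a function of chain $i$ is called, we first raise $k_i$ by one if $k_i<K$ and the parity of $k_i$ differs from that of the function's pieces. We then answer the call for the truncated function, which omits the pieces with $k>k_i$. The truncated function is nonnegative, so an answer exists for every coercive kernel. By induction, the levels and all answers are determined by the available information.

Let $u$ be a point determined by this information, and let $l\ge k\ge k_i$. By (a), the number $\ip{Y_{i,l}-Y_{i,k}}u$ is an average of $N$ conditionally independent terms of mean zero. Let $B$ bound all the values $\norm{y_{i,l}-y_{i,k}}_*$. Since $s\ge2$, the conditional variance is at most $B^2\norm u^2/N$. Hence the inequality
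\begin{equation}\label{eq:hide}
|\ip{Y_{i,l}-Y_{i,k}}u|\le\eta(1+\norm u)
\end{equation}
fails with probability at most $B^2/(N\eta^2)$. We require \eqref{eq:hide} in two situations:
\begin{itemize}
\item at each answer $u$, for the chain that was called, with $k=k_i$ and all $l>k_i$;
\item at the output, for each chain with $k_i<K$, with $(l,k)=(K,K-1)$.
\end{itemize}
These are at most $TK+m$ conditions. For large $N$ they all hold with probability at least $3/4$. Suppose that they do.

\emph{The true run coincides with the ideal run.} Consider a call. If a piece $l$ was omitted, then $k_i$ is the index of an included piece and $l\ge k_i+2$. By \eqref{eq:hide}, piece $l$ is strictly below piece $k_i$ at the answer $u$. So the true function equals the truncated one near $u$, and it dominates the truncated one everywhere. It follows that $u$ minimizes the true function plus the kernel, and that every other such minimizer also solves the truncated problem. The values and subdifferentials at $u$ agree as well. The oracle therefore gives the same answer in both runs.

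\emph{The error.} A chain needs at least $K-1$ calls to reach level $K$. So at least $m/2$ chains end with $k_i<K$. For each of them, pieces $K-1$ and $K$ and inequality \eqref{eq:hide} give
\[
f_{2i-1}(\hat x)+f_{2i}(\hat x)\ge\frac c2-\ip{Y_{i,K}-Y_{i,K-1}}{\hat x}+\eta(1+\norm{\hat x})\ge\frac c2 .
\]
Since $m\ge n/3$, we get $F(\hat x)\ge c/12$. With probability at least $1/2$, this happens and $\mathcal A$ holds. The expected error conditional on $\mathcal A$ is thus at least $c/24$. \qed

\pf{Theorem \ref{thm:lower}}
The upper bound is Theorem~\ref{thm:lip}(i), applied in $\ell_2^N(\cE)$. We construct one pattern for each lower bound.

\emph{The cotype bound.} Let $T\ge n$ and $m=\lfloor n/2\rfloor$. Let $K$ be the least even integer with $K\ge1+2T/m$, so that $K\le4T/m$. Take $e_1,\dots,e_m\in\cE$ with $\frac1m\sum_i\norm{e_i}^2=1$. Take $e_i^*\in\cE^*$ with $\norm{e_i^*}_*=\norm{e_i}$ and $\ip{e_i^*}{e_i}=\norm{e_i}^2$. Put $\varrho=\norm{\sum_i\sigma_ie_i}_{L_s}$. Let $J$ and $\nu$ be independent of each other and of the signs, and uniform on $\{1,\dots,m\}$ and $\{1,\dots,K\}$ respectively. With indices modulo $m$, define
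\[
\zeta=\frac1\varrho\sum_i\sigma_ie_{i+J},\qquad y_{i,k}=(-1)^\nu\mathbf 1_{\{\nu\le k\}}\,\sigma_ie^*_{i+J}.
\]
Let $\cG_{i,k}$ be generated by $J$, $\nu$ and $\sigma_i\mathbf 1_{\{\nu\le k\}}$. Conditions (a) and (b) hold, and
\[
\E\ip{y_{i,k}}\zeta=\frac1{\varrho K}\sum_{l\le k}(-1)^l .
\]
So this is a pattern with gap $1/(\varrho K)$. By Proposition~\ref{prop:pattern}, for large $N$,
\begin{equation}\label{eq:cot}
\Err_T\big(\ell_s^N(\cE),n\big)\ge\frac1{144\varrho K}\ge\frac{m}{576\,\varrho\,T}.
\end{equation}
For $s=2$, extremal vectors $e_i$ give $\varrho=\sqrt m/C_m$. It remains to use $m\ge n/3$ and $C_n\le\sqrt3C_m$.

\emph{The UMD bound.} We may assume $n=2$. Indeed, for larger $n$ we repeat each of the two functions $\lfloor n/2\rfloor$ times and add a zero function if needed. This multiplies $F$ by at least $2/3$.

By convexity, the multipliers in \eqref{eq:umd} may be taken in $\{-1,1\}$. Splitting each difference $d_t$ into $d_t\mathbf 1_{\{\kappa_t=-1\}}$ and $d_t\mathbf 1_{\{\kappa_t=1\}}$ makes the signs alternate. So there are martingale differences $d_1,\dots,d_\tau$, for a filtration $(\mathcal H_t)_{t=0}^\tau$, such that $\zeta=\sum_td_t$ satisfies
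\[
\norm\zeta_{L_2}=1\qquad\text{and}\qquad\Big\|\sum_t(-1)^td_t\Big\|_{L_2}\ge\beta/2 .
\]
Choose an $\cE^*$-valued $\xi$ with $\norm\xi_{L_2}=1$ that norms the alternating sum. Put $\xi_t=\E[\xi\mid\mathcal H_t]$, where time indices are clipped to $[0,\tau]$. The numbers $c_t=\E\ip{\xi_t-\xi_{t-1}}\zeta=\E\ip\xi{d_t}$ satisfy $\sum_{t=1}^\tau(-1)^tc_t\ge\beta/2$.

These numbers need not be of equal size, so we average over a random delay. Let $T\ge\tau$ and $K=2T+2$. Let $\nu$ be independent and uniform on $\{1-\tau,\dots,K\}$. Put $y_{1,k}=(-1)^\nu\xi_{k-\nu}$, and let $\cG_{1,k}$ be generated by $\nu$ and the atom of $\mathcal H_{k-\nu}$. Conditions (a) and (b) hold with $s=2$. For $2\le k\le K$,
\[
\E\ip{y_{1,k}-y_{1,k-1}}\zeta=\frac1{K+\tau}\sum_{t=1}^\tau(-1)^{k-t}c_t=\frac{(-1)^k}{K+\tau}\sum_{t=1}^\tau(-1)^tc_t .
\]
So this is a pattern with gap at least $\beta/(2(K+\tau))\ge\beta/(10T)$. Proposition~\ref{prop:pattern} completes the proof. \qed

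\pf{Theorem \ref{thm:lowerlp}}
\emph{Part (i) for $p\ge2$.} Apply \eqref{eq:cot} with $s=p$, $\cE=\ell_p^m$ and the unit vectors $e_i$. Then $\varrho=m^{1/p}$, and $\ell_p^N(\ell_p^m)$ is isometric to $\ell_p^{Nm}$. In this pattern $\norm\zeta\le1$ and $\norm{y_{i,k}}_*\le1$ always, and $1/c\le mK\le4T$. By Chebyshev's inequality, a value of $N$ polynomial in $T$ is enough in the proof of Proposition~\ref{prop:pattern}.

\emph{A reduction.} Write $\infc$ for infimal convolution, and let $\omega$ be a finite, even, convex and coercive function. A call to $f\infc\omega$ with the kernel $\psi$ can be simulated by one call to $f$ with the kernel $\psi\infc\omega$, which is coercive. To see this, let $(u,g)$ be the answer to the latter call, and let $x$ minimize $\psi(x)+\omega(u-x)$. Then $-g\in\partial\psi(x)$ and $g\in\partial\omega(x-u)$. Together with $g\in\partial f(u)$, this gives
\[
g\in\partial(f\infc\omega)(x)\qquad\text{and}\qquad(f\infc\omega)(x)=f(u)+\omega(x-u).
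\]
The same holds if $f$ is defined on a subspace $V$ and is $+\infty$ outside it. In that case we first extend the returned functional $-g$ from $V$ to a subgradient of the finite convex function $\psi\infc\omega$ at $u$, by the Hahn--Banach theorem.

\emph{Part (i) for $p<2$.} By \cite{FLM}, for some $d=O(N)$ the space $\ell_p^d$ has an $N$-dimensional subspace $V$ with a Euclidean norm $|\cdot|$ such that $|x|\le\norm x_p\le2|x|$ on $V$. Place the hard instances for $p=2$ on $V$. Take $\omega=3\norm\cdot_p$, and let $P$ be the indicator of $V$. The functions $f_i\infc\omega$ are $3$-Lipschitz on $\ell_p^d$ and equal $f_i$ on $V$, and $\norm{x^*}_p\le4$. The reduction transfers the lower bound of order $\sqrt n/T$.

\emph{Part (ii).} Take the instances of part (i), on which the error is at least $\eps_0=c_1n^\theta/T$ for an absolute constant $c_1>0$. Let $p_0=\min\{p,\max\{2,\log d\}\}$, so that $\norm\cdot_p\le\norm\cdot_{p_0}\le e\norm\cdot_p$. Take $\omega=\frac{9}{2\eps_0}\norm\cdot_{p_0}^2$. The function $\frac12\norm\cdot_{p_0}^2$ is $(p_0-1)$-smooth in $\ell_{p_0}$. Hence $\omega$, and with it each $f_i\infc\omega$, is $L$-smooth in $\ell_p$ for $L=9e^2p_0/\eps_0$. Since $f_i$ is nonnegative and $3$-Lipschitz,
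\[
\max\{0,f_i-\eps_0/2\}\le f_i\infc\omega\le f_i .
\]
So $x^*$ is still a solution, with value $0$. By the reduction, every method has expected error at least $\eps_0/2=L\eps_0^2/(18e^2p_0)$ on one of these instances. Here $R=2$, and rescaling gives the claim for all $L$ and $R$. \qed

\makeatletter\AtEndDocument{\immediate\write\@auxout{\string\newlabel{thrm:lip@}{{3.1}{}{}{theorem.3.1}{}}}}\makeatother
\end{document}
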